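\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\e}{\epsilon}
\newcommand{\f}{\varphi}
\newcommand{\Ol}{\Omega^{\log}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\centerline{\bf THE COLLAPSED LIMIT OF A STABLE DEGENERATION}
\centerline{\bf OF K\"AHLER-EINSTEIN MANIFOLDS}

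\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\noindent\small{\sc Abstract.} A family of canonically polarized manifolds over a punctured disk has a stable limit $X_0$, and the pointed limits of its K\"ahler-Einstein metrics recover the components of $X_0$. We determine the shape of the part which collapses. When distances are divided by $\log|\log|t||$, the fibers subconverge in the Gromov-Hausdorff sense, and every limit is bi-Lipschitz to one explicit finite Euclidean polyhedron, built from the chains of log canonical centers of the family. There is no restriction on the dimension or on the singularities of $X_0$. In general the polyhedron is not the essential skeleton.}

\section{Introduction}

Let $X_t$ be a family of compact Riemann surfaces of genus $g\geq2$ which degenerates to a stable curve $X_0$. The hyperbolic metrics have two kinds of limits. If we keep base points in the thick part, we obtain the components of $X_0^{\rm reg}$. Song-Sturm-Wang \cite{SSW0} use these limits to give an analytic proof of the stable reduction theorem. If instead we shrink $X_t$ to unit diameter, the thick pieces become points and the collars become segments, and we obtain the dual graph of $X_0$. This is the basis of Odaka's tropical compactification \cite{O}.

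For K\"ahler-Einstein manifolds of higher dimension, the first limit was identified by Song \cite{S} and Song-Sturm-Wang \cite{SSW1}: it is the stable limit with its non-klt locus removed. The second limit depends on the thin part, where there is no collar lemma and the curvature need not be bounded. The thin part has been described when one can write down an approximate metric. This was done for normal crossing and toroidal degenerations by Tian, Ruan and Zhang \cite{Ti,R,Z}, and for the smoothing of certain cusps by Fu-Hein-Jiang \cite{FHJ}. The goal of this paper is to find the second limit for every stable degeneration.

We first establish some notation. Let $\cX\to\Delta$ be the restriction to a small disk of a projective algebraic family of relative dimension $n$ with connected fibers. We assume it is \emph{stable}: $\cX$ is normal, $K_{\cX}$ is $\mathbb Q$-Cartier and relatively ample, $(\cX,X_0)$ is log canonical, and $X_t$ is smooth for $t\neq0$. Every algebraic family of canonically polarized manifolds over a punctured disk has such a completion after base change. Let $\omega_t$ be the metric on $X_t$ with ${\rm Ric}(\omega_t)=-\omega_t$, let $d_t$ be its distance function, and put
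$$L=-\log|t|^2,\qquad \La=\log L.$$

Let $\pi:\cY\to\cX$ be a log resolution which is an isomorphism over $\Delta^*$. Let $E_i$ be the components of its central fiber, and write
$$K_\cY+\sum E_i=\pi^*(K_\cX+X_0)+\sum a_iE_i,\qquad a_i\geq0.$$
A \emph{stratum} is a component of $\bigcap_{i\in I}E_i$ with $I\neq\emptyset$. It is an \emph{lc stratum} if $a_i=0$ for all $i\in I$. The images of the lc strata are the \emph{lc centers}. They form a finite poset $\cZ$ whose maximal elements are the components of $X_0$. For $Z\in\cZ$, let $r(Z)$ be the largest value of $|I|-1$ among the lc strata with image $Z$. This does not depend on $\cY$. Define
\begin{equation}\label{w}
w(Z)=n-\dim Z+r(Z).
\end{equation}

Let $P$ be the simplicial complex whose simplices are the chains $Z_0\supsetneq\dots\supsetneq Z_k$ in $\cZ$. We make each simplex Euclidean by giving the edge from $Z$ to $Z'$ the length
$$\sqrt{|w(Z)-w(Z')|/2}.$$
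Up to the weights, these are the orthoschemes of \cite{BM}.

The complex $P$ does not see that one center may have several branches along another. To record this, we fix a suitable semistable $\cY$ (see Section 2), and let $\cD$ be the barycentric subdivision of its dual complex. The vertices of $\cD$ are the strata. Sending a stratum $S$ to the smallest lc center $Z(S)$ containing $\pi(S)$ defines a simplicial map $\cD\to P$. We define
$$\cT=\{\text{connected components of the fibers of }\cD\to P\}.$$
Then $\cT$ is a finite complex, and each of its simplices maps isomorphically onto a simplex of $P$. We give it the resulting length metric $d_\cT$.

\begin{theorem}\label{main}
There are continuous maps $\tau_t:X_t\to\cT$ with $o(1)$-dense image, and a constant $c>0$, such that as $t\to0$, uniformly in $x,x'\in X_t$,
\begin{equation}\label{est}
c\,d_\cT(\tau_tx,\tau_tx')-o(1)\ \leq\ \frac{d_t(x,x')}{\La}\ \leq\ d_\cT(\tau_tx,\tau_tx')+o(1).
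\end{equation}
In particular, every sequence $t\to0$ has a subsequence along which $(X_t,d_t/\La)$ converges in the Gromov-Hausdorff sense to $(\cT,d_\infty)$, where $c\,d_\cT\leq d_\infty\leq d_\cT$.
\end{theorem}

Even the existence of limits does not follow from Gromov's theorem, since the Ricci curvature of the rescaled metric tends to $-\infty$.

\begin{corollary}\label{cor}
Suppose $X_0$ is not klt. Then $\diam X_t$ is comparable to $\log|\log|t||$. The fibers, rescaled to have diameter one, are precompact in the Gromov-Hausdorff topology. All their limits as $t\to0$ are bi-Lipschitz homeomorphic to $\cT$. The dimension of the limit is the largest $k$ for which there is a chain $Z_0\supsetneq\dots\supsetneq Z_k$ of lc centers.
\end{corollary}

If $n=1$, then $w=2$ at each node, and $\cT$ is the dual graph with edges of length $2$. This agrees with the collar lemma. If $\cX$ is smooth and $X_0$ has simple normal crossings, then $\cT$ is the dual complex of $X_0$, divided into unit cubes. The theorem is also parallel to the description of the asymptotic cone of an arithmetic quotient by its Tits complex \cite{Ha,JM}, with lc centers in place of rational boundary components.

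\begin{remark}
For maximal degenerations of Calabi-Yau manifolds, Kontsevich-Soibelman \cite{KS} predict that the collapsed limit is the essential skeleton, which is the dual complex of the lc strata. One might expect the same here, but this is false. Let $X_0\subset\PP^3$ be a surface of degree at least five whose only singularity is a cusp, and smooth it in a general pencil. The essential skeleton has dimension two. The only lc centers are $X_0$ and the cusp, so the limit has dimension one.
\end{remark}

\begin{remark}
We expect that \eqref{est} holds with $c=1$, so that no subsequence is needed. We do not prove this.
\end{remark}

The proof rests on an asymptotic formula for the potential. Write $\omega_t=\chi+dd^c\f_t$, where $\chi$ is a Fubini-Study form. For $Z\in\cZ$, let $s_Z$ be a smooth version of $\log|\log{\rm dist}(\cdot,Z)|$, and let $s=(s_Z)_{Z\in\cZ}$. For $\sigma\in\mathbb R^\cZ$ put
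\begin{equation}\label{Phi}
\Phi(\sigma)=\int_0^\infty\max\{w(Z):\sigma_Z>u\}\,du,\qquad\text{where }\max\emptyset=0.
\end{equation}

\begin{theorem}\label{pot}
We have $\sup_{X_t}|\f_t+\Phi(s)|=o(\La)$ as $t\to0$.
\end{theorem}

Lower bounds of log-log type were proved in \cite{DGG,SSW2,DFS}, and Tang \cite{Ta} has upper bounds under assumptions on the resolution. For Theorem \ref{main} we need the upper and lower bounds to agree to leading order at all points, including those where several centers are close at different scales.

We prove Theorem \ref{pot} in Section 3. The lower bound uses barriers pulled back from $(\PP^1)^n$. The upper bound uses a volume estimate near well chosen lc strata, and an inequality of Izumi type (compare \cite{BFJ}) to move an arbitrary point there. Section 4 proves the left inequality in \eqref{est} by the Harnack inequality. Section 5 proves the right one. There we use the method of Li \cite{Li} for converting bounds on a potential into bounds on distances.

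\section{Background}

We write $dd^c=\sqrt{-1}\partial\bar\partial$. Constants $C,c>0$ do not depend on $t$ or on the points under consideration, and $a\asymp b$ means $ca\leq b\leq Ca$. We always take $|t|$ small.

A base change does not affect the fibers or the lc centers, and changes $\La$ by a bounded amount. By \cite{KKMS} we may therefore fix a projective $\pi:\cY\to\cX$ whose central fiber $Y_0$ is reduced with simple normal crossings, and such that $\pi^{-1}(Z)$ is a union of divisors $E_i$ for every $Z\in\cZ$.

We need the following facts about lc centers.

\begin{proposition}[Ambro, Koll\'ar]\label{kollar}
An intersection of lc centers is a union of lc centers. Moreover, there is a log resolution $\pi':\cY'\to\cX$, which is an isomorphism over $\Delta^*$, with the following property. Let $S$ be $\cY'$ or an lc stratum of $\cY'$. Let $Z\subset\pi'(S)$ be an lc center, and let $z\in Z$ lie on no smaller lc center. Then every connected component of $S\cap\pi'^{-1}(z)$ meets an lc stratum $S'\subset S$ with $\pi'(S')=Z$ and $\dim S'=n-r(Z)$.
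\end{proposition}

This is contained in \cite[4.40--4.42]{K}. Indeed, take a dlt modification of $(\cX,X_0)$, and let $\cY'$ be a log resolution of it which is an isomorphism over its simple normal crossing locus. Let $S\to\tilde S\to\cX$ be the Stein factorization. By \cite[4.42]{K}, each irreducible component of the preimage of $Z$ in $\tilde S$ is the image of an lc stratum. If the component contains a point over $z$, then it maps onto $Z$, and a minimal lc stratum dominating it is also minimal among those dominating $Z$. By \cite[4.40]{K} all of the latter have the same dimension.

It follows that $Z(S)$ is well defined. It also follows that $r(Z')\geq r(Z)$ when $Z'\subset Z$, so that
\begin{equation}\label{strict}
Z'\subsetneq Z\ \Longrightarrow\ w(Z')>w(Z).
\end{equation}

\medskip
Next we recall the K\"ahler-Einstein equation. Imbed $\cX\subset\PP^N\times\Delta$ by sections $\eta_j$ of $m_0K_{\cX/\Delta}$. Put $\Omega=(\sum|\eta_j|^2)^{1/m_0}$ and $\chi=dd^c\log\Omega=\omega_{FS}/m_0$. Then
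$$\omega_t^n=(\chi+dd^c\f_t)^n=e^{\f_t}\Omega\quad\text{on }X_t.$$
The function $\f$ which equals $\f_t$ on $X_t$ is $\chi$-psh on the total space \cite{Sch}, and it is bounded above near $X_0$ \cite{SSW1}. Hence it extends to a $\chi$-psh function on any resolution.

For $Z\in\cZ$, let $f_\alpha$ be homogeneous equations of $Z$ in $\PP^N\times\Delta$, all of the same degree. Define
$$\ell_Z=A-\log\sum|f_\alpha|_{FS}^2,\qquad s_Z=\log\ell_Z,$$
where $A$ is a large constant. Then $dd^c\ell_Z\leq C\chi$ on $X_t$, with $C$ independent of $A$.

\medskip
Now we define $\tau_t$. Let $\ell_i=-\log|e_i|^2$, where $e_i$ is the section defining $E_i$ and the smooth norm is chosen so that $\ell_i\geq1$. On $X_t$ we have $\max_i\log\ell_i=\La+O(1)$.

A point of $\cD$ consists of a stratum $S$, with index set $I$, and a vector in $(0,1]^I$ whose largest entry is $1$. The vertex $S$ corresponds to $(1,\dots,1)$. For $x\in X_t$, let $I$ be the set of indices with $\log\ell_i(x)>A$. Then $x$ is close to a unique stratum with index set $I$. The vector $(\log\ell_i(x)-A)_{i\in I}$, divided by its largest entry, is a point $\hat\tau_t(x)\in\cD$. The map $\hat\tau_t$ is continuous and its image is $O(1/\La)$-dense. We let $\tau_t$ be its composition with $\cD\to\cT$.

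We imbed $P$ in $[0,1]^\cZ$ by sending the vertex $Z$ to the indicator function of $\{W\in\cZ:W\supset Z\}$. Let $\iota:\cT\to P$ be the natural map.

\begin{lemma}\label{poly}
\begin{enumerate}
\item $s(x)/\La=\iota\tau_t(x)+O(1/\La)$ on $X_t$, and $\iota$ is onto.
\item $\Phi$ is Lipschitz, positively homogeneous and nondecreasing in each variable. It is affine on the simplices of $P$ and equals $w(Z)$ at the vertex $Z$. If $\sigma\leq\sigma'$ are points of $P$ with $\Phi(\sigma')\leq\Phi(\sigma)$, then $\sigma=\sigma'$.
\item If $K\subset\cT$ is connected, then $\diam K\leq C\diam\iota(K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\pi^{-1}(Z)$ is a union of divisors, $\ell_Z\asymp1+\sum_{\pi(E_i)\subset Z}\ell_i$. Also $Z(S)\subset Z$ if and only if $S$ lies on one of these divisors. This gives the formula in (1). If $S$ is a stratum with $\pi(S)=Z$ and $Z'\subset Z$, then $S\cap\pi^{-1}(Z')$ is a union of strata, one of which maps onto $Z'$. Hence every chain lifts to $\cD$.

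For $\sigma\in P$ and $0<u<1$, the set $\{W:\sigma_W>u\}$ consists of the centers containing a single center $Z_\sigma(u)$, and the integrand in \eqref{Phi} is $w(Z_\sigma(u))$. So (2) follows from \eqref{strict}.

For (3), note that $\iota$ is bi-Lipschitz on each closed simplex, and that the intersections of $K$ with the finitely many closed simplices form a closed cover of a connected set.
\end{proof}

\medskip
Finally we introduce quasi-coordinates on $X_t$. Cover $Y_0$ by finitely many charts $(z_0,\dots,z_n)$, defined near the closed unit polydisk, in which $t=z_0\cdots z_k$. We require that the polydisks $|z_j|<e^{-A}$ still cover $Y_0$, that each stratum has a chart centered at a general point, and that the image of each chart in $\PP^N$ stays away from some hyperplane. Let $\Ol$ be the volume form on $X_t$ defined by $\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_k}{z_k}\wedge dz_{k+1}\wedge\dots\wedge dz_n$. Then
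\begin{equation}\label{vol}
\Omega\asymp\prod_{j\leq k}|z_j|^{2a_j}\ \Ol.
\end{equation}

Let $x\in X_t$ lie in one of the small polydisks. For $j\leq k$ put $\la_j=-\log|z_j(x)|^2$, and renumber so that $\la_0\geq\dots\geq\la_k$. Thus $\la_0\asymp L$. With $\kappa=1/(100n)$, define a local biholomorphism $p_x:4\D^n\to X_t$ by
$$z_j=z_j(x)e^{\kappa\la_j\zeta_j}\quad(1\leq j\leq k),\qquad z_j=z_j(x)+\kappa\zeta_j\quad(j>k),$$
and $z_0=t/(z_1\cdots z_k)$. On its image, $-\log|z_j|^2\asymp\la_j$ for $0\leq j\leq k$.

We call $B_x=p_x(\D^n)$ a \emph{box} and $B_x'=p_x(\frac12\D^n)$ a \emph{half box}. Let $\mu_x$ be the push-forward of the normalized Lebesgue measure of $\D^n$. Counting sheets gives
\begin{equation}\label{mu}
\mu_x\leq C\,\frac{\Ol}{\la_1\cdots\la_k}\ \text{ on }B_x,\qquad \mu_x\geq c\,\frac{\Ol}{\la_1\cdots\la_k}\ \text{ on }B_x'.
\end{equation}
The fiber $X_t$ is covered by at most $C\La^n$ half boxes.

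\section{Limits of K\"ahler-Einstein potentials}

We begin with the lower bound in Theorem \ref{pot}. Fix a box as above. For $0\leq m\leq k$, let $S_m$ be the stratum given by $z_0=\dots=z_m=0$, and let $d_m=\dim\pi(S_m)$. Put $\la_{k+1}=1$ and
$$H_x=\sum_{m=0}^k(n-d_m+m)\log\frac{\la_m}{\la_{m+1}}.$$

\begin{lemma}\label{barrier}
There is a $\chi$-psh function $b_x$ on $X_t$ with $|b_x|\leq C$ and
$$(\chi+dd^cb_x)^n\geq c\,e^{-H_x}\Ol\quad\text{on }B_x'.$$
\end{lemma}

\begin{proof}
Choose general linear forms $\xi_0,\dots,\xi_n$ on $\PP^N$, with $\xi_0\neq0$ on the chart, and let $y_i=\xi_i/\xi_0$. Then $y_1,\dots,y_n,t$ are algebraically independent on $\cX$, and the last $d_m$ of the $y_i$ are algebraically independent on $\pi(S_m)$.

Put $d_{-1}=n$ and $d_{k+1}=0$. We say that $i$ has level $m$ if $n-d_{m-1}<i\leq n-d_m$, and we then set $\nu_i=\la_m$. Summation by parts gives
\begin{equation}\label{abel}
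e^{H_x}=\nu_1\cdots\nu_n\cdot\la_1\cdots\la_k.
\end{equation}
For $0\leq m\leq k+1$, let $y^{(m)}$ denote the last $d_{m-1}$ of the functions $y_i$.

\medskip\noindent
{\it Step 1. There is $K$ with the following property. If $G\subset\C^{d_{m-1}}$ has Lebesgue measure at most $e^{-K\la_m}$ and $d_{m-1}>0$, then $\mu_x\{y^{(m)}\in G\}\leq1/(2n)$.}

Let $D_j=z_j\partial_j-z_0\partial_0$ for $1\leq j\leq k$, and $D_j=\partial_j$ for $j>k$. These fields are tangent to the fibers. If $m\geq1$, those with $j\geq m$ span the tangent space of $S_{m-1}$ at a general point. So some maximal minor $J$ of $(D_jy^{(m)})_{j\geq m}$ does not vanish identically on $S_{m-1}$. If $m=0$, let $J=\det(D_jy_i)\not\equiv0$.

Write $J=\sum c_\alpha(z_{k+1},\dots,z_n)z_0^{\alpha_0}\cdots z_k^{\alpha_k}$. If $m\geq1$, there is an $\alpha$ with $\alpha_0=\dots=\alpha_{m-1}=0$ and $c_\alpha\not\equiv0$. In the Laurent expansion of $J|_{X_t}$, the coefficient of $z_1^{\alpha_1}\cdots z_k^{\alpha_k}$ is $c_\alpha+O(t)$. If $m=0$, some Laurent coefficient has the form $t^q(c_\alpha+O(t))$ with $c_\alpha\not\equiv0$. In both cases Cauchy's inequality gives
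$$\sup_{B_x}|J|\geq e^{-C\la_m}.$$
The function $\log|J\circ p_x|$ is psh and bounded above on $4\D^n$, so its $L^1$ norm on $\D^n$ is at most $C\la_m$. Hence $|J|\geq e^{-C_1\la_m}$ outside a set of $\mu_x$-measure $1/(4n)$.

Now freeze the variables $\zeta_j$ which do not occur in the minor. In the other variables, the Jacobian of $y^{(m)}\circ p_x$ has modulus at least $c|J|$. Each value has at most $C\la_m^n$ regular preimages. Here $\la_m^n$ bounds the number of sheets of the exponentials, and the number of isolated solutions in the variables $z_j$ is uniformly bounded in a compact analytic family. By the area formula and Fubini's theorem,
$$\mu_x\{y^{(m)}\in G\}\leq\frac1{4n}+C\la_m^ne^{2C_1\la_m}|G|,$$
which proves the claim.

\medskip\noindent
{\it Step 2.} On $(\PP^1)^n$ consider the K\"ahler form $\beta=\sum\nu_i^{-1}dd^c\log(1+|y_i|^2)$. We claim that there is $\alpha>0$ such that
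\begin{equation}\label{skoda}
\int e^{-\alpha v\circ y}\,d\mu_x\leq C\qquad\text{for all $\beta$-psh $v$ with }\sup v=0.
\end{equation}
Let $v_i(y_i,\dots,y_n)$ be the supremum of $v$ over $y_1,\dots,y_{i-1}$. Thus $v_1=v$ and $v_{n+1}=0$. For almost every $(y_{i+1},\dots,y_n)$, the function $\nu_i(v_i-v_{i+1})$ of $y_i$ is $\omega_{FS}$-subharmonic with supremum zero. So in a bounded region the set $\{v_i-v_{i+1}<-K'\}$ has measure at most $Ce^{-cK'\nu_i}$. If $i$ has level $m$, this set is defined by a condition on $y^{(m)}$. For $K'$ large, Step 1 shows that its $\mu_x$-measure is at most $1/(2n)$.

It follows that $v\circ y\geq-nK'$ at some point of $B_x$. After adding a bounded potential of $\beta$, the functions $v\circ y\circ p_x$ therefore form a relatively compact family of psh functions on $4\D^n$. Skoda's uniform integrability theorem gives \eqref{skoda}.

\medskip\noindent
{\it Step 3.} We use \cite[Theorem A]{DGG}. It says that if a probability measure $\mu$ satisfies $\int e^{-\alpha v}d\mu\leq C$ for all $\beta$-psh $v$ with $\sup v=0$, then the normalized solution of $(\beta+dd^cv)^n=(\int\beta^n)\mu$ is bounded in terms of $n,\alpha,C$ alone. Let $v$ be the solution for $\mu=y_*\mu_x$, and put
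$$b=\frac1{m_0n}\Big(v\circ y+\sum_i\nu_i^{-1}\log\big(|\xi_0|_{FS}^2+|\xi_i|_{FS}^2\big)\Big).$$
This is a $\chi$-psh function on $X_t$. It is uniformly bounded above, and uniformly bounded on the chart. There it satisfies
$$(\chi+dd^cb)^n\geq c\,y^*(\beta+dd^cv)^n\geq c\,(\nu_1\cdots\nu_n)^{-1}\mu_x.$$
Take $b_x=\max(b,-C)$ with $C$ large, and apply \eqref{mu} and \eqref{abel}.
\end{proof}

\begin{proposition}\label{lower}
We have $\f_t\geq-\Phi(s)-o(\La)$. In particular $|\f_t|\leq C\La$.
\end{proposition}

\begin{proof}
We first claim that
\begin{equation}\label{HPhi}
e^{-H_x}\Ol\geq\La^{-C}e^{-\Phi(s)}\Omega\quad\text{on }B_x.
\end{equation}
If $a_j>0$ and $\la_j\geq\La^2$ for some $j$, this is clear from \eqref{vol}, since $H_x\leq C\La$. Otherwise $S_m$ is an lc stratum whenever $\la_m\geq\La^2$. For such $m$ the center $Z=\pi(S_m)$ satisfies $n-d_m+m\leq w(Z)$ and $s_Z\geq\log\la_m-C$. Thus $H_x\leq\Phi(s)+C\log\La$, and \eqref{HPhi} follows.

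Let $b$ be the average of the functions $b_x$ over a cover by at most $C\La^n$ half boxes. Then $|b|\leq C$ and
$$(\chi+dd^cb)^n\geq\La^{-C}e^{-\Phi(s)}\Omega\quad\text{on }X_t.$$

Fix $\e>0$. By mollifying $\Phi$ and adding a small affine function, we obtain a smooth $\Psi$ on $[0,2]^\cZ$ with $\Phi\leq\Psi\leq\Phi+\e$ and $c(\e)\leq\partial_Z\Psi\leq2n+1$. Let $\psi=-\La\Psi(s/\La)$. Since
$$dd^c(-s_Z)\geq\sqrt{-1}\,\partial s_Z\wedge\bar\partial s_Z-C\chi/\ell_Z,$$
we have
$$dd^c\psi\geq\Big(c(\e)-\frac{C(\e)}\La\Big)\sum_Z\sqrt{-1}\,\partial s_Z\wedge\bar\partial s_Z-\frac\chi2\geq-\frac\chi2$$
for small $t$, because the constant $A$ in $\ell_Z$ is large. Also $\psi\leq-\Phi(s)$. Hence $u=\frac12b+\psi-C\log\La$ is $\chi$-psh and satisfies $(\chi+dd^cu)^n\geq e^u\Omega$, if $C$ is large. The comparison principle gives $\f_t\geq u\geq-\Phi(s)-\e\La-C\log\La$.
\end{proof}

The upper bound requires two lemmas. The first bounds the volume near a chain of subvarieties.

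\begin{lemma}\label{cap}
Let $Z_0\supset\dots\supset Z_k$ be lc centers of dimensions $d_m$, and put $d_{-1}=n$. Let $\la_0\geq\dots\geq\la_k$ be large numbers, and let $U=\{x\in X_t:\ell_{Z_m}(x)\geq\la_m\text{ for all }m\}$. Then
$$\int_U\omega_t^n\leq C\La^n\prod_m\la_m^{-(d_{m-1}-d_m)}.$$
\end{lemma}

\begin{proof}
Choose homogeneous polynomials $g_1,\dots,g_n,g_0$ of the same degree, with no common zero on $X_0$, such that $g_i$ vanishes on $Z_m$ for $1\leq i\leq n-d_m$. They can be chosen one at a time, because the previous zero set has pure dimension $n-i+1>d_m$. They define a finite map $G:X_t\to\PP^n$ of fixed degree.

Put $\nu_i=\la_m$ for $n-d_{m-1}<i\leq n-d_m$. The set $G(U)$ is covered by at most $n+1$ polydisks in the standard affine charts, with radii $e^{-c\nu_i}$ for $1\leq i\leq n-d_k$ and with the other radii equal to $1$. Over the concentric polydisk of radius $3$, the form $\chi$ has a bounded potential $\rho$. The sum $v$ of $\f_t+\rho$ over the fibers of $G$ is psh. It satisfies $|v|\leq C\La$ and $(dd^cv)^n\geq G_*\omega_t^n$. The lemma follows because the Bedford-Taylor capacity of a polydisk with radii $r_i$ in $3\D^n$ is $C\prod(\log(3/r_i))^{-1}$.
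\end{proof}

The second lemma says that a bounded $\chi$-psh function is almost constant along the fibers of $\pi'$, provided we allow a loss of scale. Let $S$ be a stratum of $\cY'$, or a neighborhood of the central fiber. Fix a K\"ahler form $\theta$ on $\cY'$, and use it to define balls in $S$. We call a function $v$ on $S$ \emph{$\la$-admissible} if
$$|v|\leq C\La\quad\text{and}\quad v\text{ is }\big(\chi+C\La\la^{-1}\theta\big)\text{-psh}.$$
Here $\la\geq L^\e$ for some fixed $\e>0$, so that $\La/\la=o(1)$. The constant $C$ may grow in the course of a bounded number of steps.

If $v$ is $\la$-admissible, there is a $\la$-admissible function $R_\la v$ with
\begin{equation}\label{R}
R_\la v(y)=\sup_{B(y,e^{-\la})}v+O(\La/\la).
\end{equation}
This is the standard regularization \cite{BK}. In each chart, add a local potential to $v$, take the supremum over coordinate balls of radius $e^{-\la}$, and subtract the potential. The supremum is convex in the logarithm of the radius, so changing the radius by a bounded factor changes it by $O(\La/\la)$. Thus the local functions agree on overlaps up to $O(\La/\la)$. They are glued by adding cutoff functions of that size and taking the maximum.

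\begin{lemma}\label{izumi}
Fix $\e>0$ and a sequence $t\to0$. Let $\la\geq L^{2\e}$, and let $v$ be $\la$-admissible on $S$. Suppose $y,y'$ lie in the same connected component of a fiber of $\pi'|_S$ over $X_0$. All these data may depend on $t$. Then
$$\sup_{B(y,e^{-\la})}v\ \leq\ \sup_{B(y',\,\exp(-\la L^{-\e}))}v+o(1).$$
\end{lemma}

\begin{proof}
We may pass to subsequences. The fibers of $\pi'|_S$ form a bounded family. So $y$ and $y'$ are the images of marked points under a stable map $\Gamma_t\to S$, of bounded genus and degree, whose image lies in the fiber. The space of such maps is compact \cite{FP}. We may therefore cut $\Gamma_t$ into a fixed number of pieces of the following kinds:
\begin{itemize}
\item connected pieces of uniformly bounded geometry;
\item unit disks centered at the marked points;
\item necks $\{ab=\nu,\ |a|,|b|\leq1\}$, where $\nu\to0$ and $\nu=0$ is allowed.
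\end{itemize}
The disks and necks are mapped into small coordinate balls. Let $M$ be the number of necks, and put $\e'=\e/(4M+4)$.

Let $h$ be $\la$-admissible. Since $\chi$ vanishes on $\Gamma_t$,
$$\int_{\Gamma_t}\sqrt{-1}\,\partial h\wedge\bar\partial h=-\int_{\Gamma_t}(h-\inf h)\,dd^ch\leq C\La^2/\la.$$
So the averages of $h$ over the boundary circles of a piece of the first kind agree up to $o(1)$. The averages over concentric circles in a disk or a neck, at logarithmic distance $l$, differ by at most $C\La\sqrt{l/\la}$. This is $o(1)$ when $l\leq\la L^{-\e'}$.

Start with $h=R_\la v$. Up to $o(1)$, the value $h(y)$ is at most the average of $h$ over the boundary of the disk at $y$. We carry this bound along a path of pieces leading to $y'$. The only difficulty is a neck with $\log(1/|\nu|)>\la L^{-\e'}$, which we enter at $|a|=1$ and leave at $|b|=1$.

On such a neck the map has the form $q+f_1(a)+f_2(b)$, with $f_1(0)=f_2(0)=0$. Put $\la'=\la L^{-2\e'}$. The circle $|a|=e^{-2\la'}$ is mapped into $B(q,e^{-\la'})$. Hence the average of $h$ over $|a|=1$ is at most $h'(q)+o(1)$, where $h'=R_{\la'}h$. The boundary of the disk $b\mapsto q+f_2(b)$ is within $C|\nu|$ of the exit circle. By the maximum principle, the image of this disk under $\pi'$ has diameter $O(|\nu|)$, so a local potential of $\chi$ is constant on it up to $o(1)$. The sub-mean inequality on the disk now shows that $h'(q)$ is at most the average of $R_{\la'}h'$ over the exit circle, up to $o(1)$. We continue with $R_{\la'}h'$ and $\la'$ in place of $h$ and $\la$.

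After at most $M$ such replacements we reach the disk at $y'$, with a function $h$ and a parameter $\la''\geq\la L^{-2M\e'}$. We move to the circle of radius $\exp(-\la''L^{-\e'})$. By \eqref{R}, the values of $h$ on this circle are at most the right side of the asserted inequality.
\end{proof}

\noindent{\it Proof of Theorem \ref{pot}.}
By Proposition \ref{lower} and Lemma \ref{poly}, it suffices to prove the following. If $x=x_t\in X_t$ and $s(x)/\La\to\sigma\in P$ along a sequence, then $\limsup\f(x)/\La\leq-\Phi(\sigma)$. We pass to subsequences freely.

Let $Z_0\supsetneq\dots\supsetneq Z_k$ span the open simplex containing $\sigma$. Put $\sigma_m=\sigma_{Z_m}$ and $\sigma_{k+1}=0$, so that $1=\sigma_0>\dots>\sigma_k>0$ and
$$\Phi(\sigma)=\sum_m(\sigma_m-\sigma_{m+1})w(Z_m).$$
Fix $\e>0$ with $4\e<\sigma_m-\sigma_{m+1}$ for all $m$, and put
$$\la_m=L^{\sigma_m-\e},\qquad\la_m'=L^{\sigma_m-2\e}.$$
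Let $S_{-1}$ be a neighborhood of the central fiber of $\cY'$. Let $y_{-1}=x$ and $v_{-1}=\max(\f,-(2n+1)\La)$.

We construct lc strata $S_0\supset\dots\supset S_k$ of $\cY'$, points $y_m\in S_m$, and $\la_m'$-admissible functions $v_m$ on $S_m$, such that
\begin{gather*}
\pi'(S_m)=Z_m,\qquad\dim S_m=n-r(Z_m),\\
{\rm dist}(\pi'(y_m),x)\leq Ce^{-\la_m},\qquad v_{m-1}(y_{m-1})\leq v_m(y_m)+o(1).
\end{gather*}
Suppose this is done up to $m-1$. The distance from $\pi'(y_{m-1})$ to $Z_m$ is at most $\exp(-L^{\sigma_m-o(1)})$. By the \L ojasiewicz inequality there is $y\in S_{m-1}\cap\pi'^{-1}(Z_m)$ within $e^{-\la_m}$ of $y_{m-1}$. The point $\pi'(y)$ is within $Ce^{-\la_m}$ of $x$. It lies on no lc center $Z\subsetneq Z_m$, since $\sigma_Z\leq\sigma_{m+1}$ for such $Z$. Proposition \ref{kollar} gives $S_m$, and a point $y_m\in S_m$ in the same connected component of the fiber of $\pi'|_{S_{m-1}}$ as $y$. Put $v_m=(R_{\la_m'}v_{m-1})|_{S_m}$. Since $v_{m-1}$ is $\la_m$-admissible, Lemma \ref{izumi} gives the required inequality.

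Take a normal crossing chart of $\cY'$ containing $y_k$. Let $I_m$ be the set of indices of the coordinates vanishing on $S_m$, so that $|I_m|=r(Z_m)+1$, and let $I_{-1}=\emptyset$. Unwinding \eqref{R}, we find a point $q$ in the chart with
$$\f(x)\leq v_{-1}(q)+o(1),\qquad|z_j(q)|\leq Ce^{-\la_m'}\quad\text{for }j\in I_m\setminus I_{m-1}.$$
We apply the maximum principle on a polydisk in the total space. It gives a point $q'$ with $v_{-1}(q)\leq v_{-1}(q')+C$, such that $-\log|z_j(q')|^2=\la_m'$ for $j\in I_m\setminus I_{m-1}$, while the other coordinates have a fixed nonzero modulus. This point lies on a smooth fiber $X_{t'}$ with $-\log|t'|\asymp\la_0'$.

Form the box $B$ at $q'$ in $X_{t'}$, treating the coordinates outside $I_k$ like $z_{k+1},\dots,z_n$ in Section 2. Multiplicities in the central fiber of $\cY'$ only change the constants in \eqref{mu}. On $B$ we have $\Omega\asymp\Ol$, because $S_k$ is an lc stratum. We also have $\ell_{Z_m}\geq c\la_m'$ there. Put $\la'_{k+1}=1$. The sub-mean inequality, \eqref{mu} and Lemma \ref{cap} give
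$$e^{\f(q')}\leq C\int e^\f d\mu_{q'}\leq C\prod_m\Big(\frac{\la_m'}{\la_{m+1}'}\Big)^{-r(Z_m)}\int_B\omega_{t'}^n\leq C\La^n\prod_m\Big(\frac{\la_m'}{\la_{m+1}'}\Big)^{-w(Z_m)}.$$
Thus $\f(q')\leq-\La\Phi(\sigma)+C\e\La$. The same bound holds for $v_{-1}(q')$, since $\Phi(\sigma)\leq2n$. Hence it holds for $\f(x)$, up to $O(1)$. Now let $\e\to0$. \qed

\section{Separation of points in the limit}

In this section we prove the left inequality in \eqref{est}. Balls and averages refer to $\omega_t$, and $\Delta=\tr_{\omega_t}dd^c$.

We use two consequences of ${\rm Ric}=-1$, which follow from Moser iteration \cite{SC}. Their constants $C,p>0$ depend only on $n$, and no lower bound on the volume is needed.
\begin{enumerate}
\item[(a)] If $h>0$ and $\Delta h\leq h$, then the average of $h^p$ over $B(x,3)$ is at most $C\inf_{B(x,3)}h^p$.
\item[(b)] If $u\geq0$ and $\Delta u\geq-n$, then $u(x)$ is at most $C$ plus $C$ times the average of $u$ over $B(x,1)$.
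\end{enumerate}

\begin{proposition}\label{lip}
For all $x,x'\in X_t$ we have $|s(x)-s(x')|\leq C\,d_t(x,x')+o(\La)$.
\end{proposition}

\begin{proof}
We have $\Delta\f=n-\tr_{\omega_t}\chi$ and $\Delta\ell_Z\leq C_1\tr_{\omega_t}\chi$. Since $|\f|\leq C\La$, we can choose $C_2$ so that
$$h_Z=\ell_Z+C_1\f+C_2\La$$
satisfies $h_Z\geq\La$, $\Delta h_Z\leq C_1n\leq h_Z$ and $\log h_Z=s_Z+O(\log\La)$. Define
$$\underline s_Z(x)=\log\inf_{B(x,1)}h_Z,\qquad\underline s=(\underline s_Z)_{Z\in\cZ}.$$
By (a) and volume doubling, $|\underline s(x)-\underline s(x')|\leq C$ when $d_t(x,x')\leq1$. Hence $|\underline s(x)-\underline s(x')|\leq Cd_t(x,x')+C$ for all $x,x'$. It remains to show that $s=\underline s+o(\La)$ at every point.

By definition $s\geq\underline s(x)-O(\log\La)$ on $B(x,1)$. By (a) and Chebyshev's inequality, $s=\underline s(x)+O(\log\La)$ on all but a fraction $C\La^{-p}$ of this ball. In particular $\underline s(x)/\La$ is within $o(1)$ of $P$. Consider
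$$u=\max\{-\f-\Phi(\underline s(x)),\,0\}.$$
Then $\Delta u\geq-n$ weakly and $u\leq C\La$. By Theorem \ref{pot}, $u=o(\La)$ on all but a fraction $o(1)$ of $B(x,1)$. So (b) gives $u(x)=o(\La)$. Applying Theorem \ref{pot} at $x$, we obtain
$$\Phi(s(x))\leq\Phi(\underline s(x))+o(\La).$$

Thus, along any sequence, limits $\sigma$ of $\underline s(x)/\La$ and $\sigma'$ of $s(x)/\La$ are points of $P$ with $\sigma\leq\sigma'$ and $\Phi(\sigma')\leq\Phi(\sigma)$. They are equal by Lemma \ref{poly}(2).
\end{proof}

Now let $\gamma$ be a minimizing geodesic from $x$ to $x'$. The set $\tau_t(\gamma)$ is connected. By Proposition \ref{lip} and Lemma \ref{poly}(1), its image in $P$ has diameter at most $Cd_t(x,x')/\La+o(1)$. Lemma \ref{poly}(3) then gives the left inequality in \eqref{est}.

\section{Existence of short paths}

Let $f$ be a $1$-Lipschitz function on $(X_t,d_t)$. We estimate first its averages over boxes, then its values at most points, and finally its values at all points. All estimates will be uniform in $f$.

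In each chart write $\omega_t=dd^c\phi$, where $\phi$ is $\f$ plus a bounded potential of $\chi$. By Theorem \ref{pot}, the oscillation of $\phi\circ p_x$ on $4\D^n$ is at most $\eta\La$, where $\eta=\eta(t)\to0$. In the Euclidean metric of $4\D^n$ we have
\begin{equation}\label{grad}
|\nabla(f\circ p_x)|^2\leq C\Delta(\phi\circ p_x).
\end{equation}
Let $\bar f(x)=\int f\,d\mu_x$. The Poincar\'e inequality gives $\int|f-\bar f(x)|^2d\mu_x\leq C\La$.

Suppose that $\hat\tau_t(x)$ and $\hat\tau_t(x')$ are at distance $O(1/\La)$ in $\cD$, for a fixed nondegenerate simplicial metric. Then $x$ and $x'$ are joined by a bounded chain of boxes in which consecutive ones overlap in a definite proportion of their measure. This is because the open strata are connected, and so are the tori $\{z_0\cdots z_k=t,\ |z_j|\text{ fixed}\}$. Therefore
\begin{equation}\label{near}
|\bar f(x)-\bar f(x')|\leq C\sqrt\La
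\end{equation}
for such points, whichever charts are used.

\begin{lemma}\label{avg}
We have $|\bar f(x)-\bar f(x')|\leq\La\,d_\cT(\tau_tx,\tau_tx')+o(\La)$.
\end{lemma}

\begin{proof}
Take the chart centered at a general point of a stratum, with $t=z_0\cdots z_k$, and use $z_1,\dots,z_n$ as coordinates on $X_t$. For $u\in[C,\La-C]^k$, let $F(u)$ and $\bar\phi(u)$ be the averages of $f$ and $\phi$ over the set where $-\log|z_j|^2=e^{u_j}$ for $1\leq j\leq k$, and where the other coordinates range over a fixed small polydisk. The function $\bar\phi$ is convex in the variables $e^{u_j}$, on a slightly larger domain. It is bounded by $C\La$, so $|\partial\bar\phi/\partial u_j|\leq C\La$.

Let $\partial_c=\sum c_j\,\partial/\partial u_j$ with $c_j$ constant. The squared length of this vector field on $X_t$ is
$$\frac12\sum_{i,j}c_ic_je^{u_i+u_j}z_i\bar z_j\phi_{i\bar j}.$$
Averaging and applying the Cauchy-Schwarz inequality, we obtain
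\begin{equation}\label{key}
(\partial_cF)^2\leq\frac12\Big(\partial_c^2\bar\phi-\sum_jc_j^2\frac{\partial\bar\phi}{\partial u_j}\Big).
\end{equation}
Take $c$ to be a coordinate vector and integrate. This gives $\int(\partial F/\partial u_j)^2du_j\leq C\La$ along every coordinate line. Hence $F(u)=\bar f(x)+O(\sqrt\La)$ for the corresponding points $x$, and the functions $\sigma\mapsto F(\La\sigma)/\La$ are uniformly H\"older continuous with exponent $\frac12$.

The cubes $\{\sigma_0=1,\ 0\leq\sigma_j\leq1\}$ obtained from all strata and all choices of $z_0$ cover $\cD$. By \eqref{near}, the rescaled functions agree on common faces up to $o(1)$. So along a subsequence of any sequence $(t,f)$ with $t\to0$, after subtracting constants from $f$, there is a continuous function $F_\infty$ on $\cD$ with
$$\bar f/\La=F_\infty\circ\hat\tau_t+o(1).$$

Consider the simplex $1>\sigma_1>\dots>\sigma_k>0$ in one of the cubes. Its vertices are the strata $S_m=\{z_0=\dots=z_m=0\}$. Put $w_m=w(Z(S_m))$. By Theorem \ref{pot} and Lemma \ref{poly}, on this simplex
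$$\frac{\bar\phi(\La\sigma)}\La\ \longrightarrow\ -w_0-\sum_{m=1}^k(w_m-w_{m-1})\sigma_m$$
uniformly. After rescaling, the term $\partial_c^2\bar\phi$ in \eqref{key} carries a factor $1/\La$, so it tends to zero as a distribution. By weak lower semicontinuity,
$$(\partial_cF_\infty)^2\leq\frac12\sum_{m=1}^k(w_m-w_{m-1})c_m^2$$
almost everywhere. The right side is exactly the pull-back of the Euclidean metric of $P$ to this simplex. The same argument applies to every ordering of the coordinates. Thus $F_\infty$ is constant on the connected components of the fibers of $\cD\to P$, and it descends to a $1$-Lipschitz function on $\cT$. Since the sequence was arbitrary, the lemma follows.
\end{proof}

\begin{lemma}\label{good}
For every fixed $K\geq1$ there is a set $\mathcal G_t\subset X_t$ such that
$${\rm Vol}(X_t\setminus\mathcal G_t)\leq e^{C\La}\,2^{-K\La},$$
with $C$ independent of $K$, and such that the right inequality in \eqref{est} holds for $x,x'\in\mathcal G_t$.
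\end{lemma}

\begin{proof}
Fix a box $B_x$, and pull back $f$ and $\phi$ by $p_x$. For $\zeta\in\D^n$ and $i\geq0$, let $f_i(\zeta)$ be the average of $f$ over the Euclidean ball $B(\zeta,2^{-i})$, and put
$$m_i(\zeta)=2^{(2n-2)i}\int_{B(\zeta,2^{-i})}\Delta\phi.$$
By \eqref{grad} and the Poincar\'e inequality, $|f_i-f_{i+1}|\leq C\sqrt{m_i}$ and $|f_0-\bar f(x)|\leq C\sqrt\La$.

Jensen's formula gives $\sum_im_i(\zeta)\leq C\eta\La$. Hence
$$\sum_{i\leq K\La}\sqrt{m_i(\zeta)}\leq C\sqrt{K\eta}\,\La=o(\La).$$
On the other hand, $\int_{\D^n}m_i\leq C4^{-i}\La$. So $\sum_{i>K\La}\sqrt{m_i}\leq1$ outside a set of measure $C2^{-K\La}\sqrt\La$, and this set does not depend on $f$. Outside it we have $|f(\zeta)-\bar f(x)|=o(\La)$.

Let $\mathcal G_t$ be the union of the images of these good points, over a cover of $X_t$ by at most $C\La^n$ half boxes. On each half box, $\omega_t^n=e^\f\Omega\leq CL^n\mu_x$. This gives the volume bound. For $x,x'\in\mathcal G_t$, apply Lemma \ref{avg} to $f=d_t(x,\cdot)$ and to the centers of the corresponding boxes.
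\end{proof}

\noindent{\it Proof of Theorem \ref{main}.}
By Lemma \ref{good}, for $K$ large and $t$ small, the set $\mathcal G_t$ has at least half of the fixed total volume, and its diameter is at most $(\diam\cT+1)\La$. Suppose some point has distance greater than $1$ from $\mathcal G_t$. Since $X_t$ is connected, there is such a point $x$ at distance less than $2$. The Bishop-Gromov inequality gives
$${\rm Vol}\,B(x,1)\geq e^{-C'\La},$$
with $C'$ independent of $K$. But $B(x,1)$ misses $\mathcal G_t$, and this contradicts Lemma \ref{good} if $K$ is large enough.

Thus every point is within distance $1$ of $\mathcal G_t$. By the left inequality in \eqref{est}, moving a point by distance $1$ changes its image under $\tau_t$ by $o(1)$. So the right inequality extends from $\mathcal G_t$ to all of $X_t$.

For the last statement, choose maps $j_t:\cT\to X_t$ with $d_\cT(\tau_tj_t(p),p)=o(1)$ uniformly in $p$. By \eqref{est}, the image of $j_t$ is $o(\La)$-dense, and the functions $d_t(j_t(\cdot),j_t(\cdot))/\La$ on $\cT\times\cT$ are asymptotically equicontinuous. A subsequence therefore converges uniformly to a metric $d_\infty$ with $c\,d_\cT\leq d_\infty\leq d_\cT$. Along this subsequence the $j_t$ are Gromov-Hausdorff approximations. \qed

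\medskip
\noindent{\it Proof of Corollary \ref{cor}.}
By inversion of adjunction, $X_0$ is klt if and only if it is the only lc center. Otherwise $P$ is connected and is not a point. The map $\iota:\cT\to P$ is onto and is injective on simplices, so $\dim\cT=\dim P\geq1$. All the assertions now follow from Theorem \ref{main}. \qed

\end{document}
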